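\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\renewcommand\S{\mathbb{S}}
\newcommand\les{\lesssim}
\newcommand\calB{\mathcal B}
\newcommand\calC{\mathcal C}
\newcommand\calE{\mathcal E}
\newcommand\calG{\mathcal G}
\newcommand\calH{\mathcal H}
\newcommand\calI{\mathcal I}
\newcommand\calK{\mathcal K}
\newcommand\calN{\mathcal N}
\newcommand\calP{\mathcal P}
\newcommand\calR{\mathcal R}
\newcommand\calS{\mathcal S}
\newcommand\lto{\rightsquigarrow}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The optimal uniqueness theorem for the magnetic Calder\'on problem: the case of square integrable vector potentials}
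\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\geq 3$ the Cauchy data of $-(\nabla+iA)^2+q$ determine the magnetic field $dA$ when $A\in L^2$, and that they determine $q$ under an almost optimal integrability condition. No smallness is assumed, and the result is false for $A$ in weak $L^2$. The bilinear restriction estimates used in problems of this kind are replaced by a count of the waves for which such estimates fail.
\end{abstract}

\maketitle

\section{Introduction}

For $n\geq 3$, let $\Omega\subset\R^n$ be a bounded open set. We say that $(A,q)$ is an admissible pair if
\begin{equation}\label{adm}
A\in L^2(\R^n;\R^n),\qquad q=V+W,\qquad 0\leq V\in L^1(\R^n),\qquad W\in L^{\frac n2}(\R^n;\C),
\end{equation}
and $A,V,W$ vanish outside $\Omega$. With $\nabla_A=\nabla+iA$, the form and the energy space of such a pair are
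\[
Q_{A,q}(u,v)=\int \nabla_Au\cdot\overline{\nabla_Av}+qu\bar v\,dx,\qquad
\calH_{A,q}=\{u\in L^2(\R^n):\ \nabla_Au\in L^2,\ V^{\frac12}u\in L^2\}.
\]
The conditions $A\in L^2$ and $V\in L^1$ are exactly what makes the energy of test functions finite. If $u$ is locally in $\calH_{A,q}$, then $L_{A,q}u=-\nabla_A\cdot\nabla_Au+qu$ is the distribution $\varphi\mapsto Q_{A,q}(u,\varphi)$.

Let $u\in\calH_{A,q}$ solve $L_{A,q}u=0$ in $\Omega$. Its Dirichlet datum is $u|_{\R^n\setminus\Omega}$. Its Neumann datum is the distribution
\[
\varphi\mapsto\int_\Omega\nabla_Au\cdot\overline{\nabla_A\varphi}+qu\bar\varphi\,dx,
\]
which is supported on $\partial\Omega$. The set of all such pairs of data is denoted by $\calC_{A,q}$. If $\Omega$ is Lipschitz, $A\in L^n$ and $V=0$, then $\calH_{A,q}=H^1$, and two such sets agree exactly when the usual sets of boundary values $(u,\partial_{\mathbf n} u+i(A\cdot \mathbf n)u)$ agree. In particular they agree when the Dirichlet-to-Neumann maps exist and are equal. Adding to $A$ the gradient of a real function in $C_c^\infty(\Omega)$ leaves $\calC_{A,q}$ unchanged. The magnetic Calder\'on problem asks whether $\calC_{A,q}$ determines $dA$ and $q$.

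For $A=0$ the problem was solved by Sylvester and Uhlmann \cite{SU}, along with Calder\'on's problem for smooth conductivities. Their method uses solutions that grow like $e^{\tau x_1}$. After this factor is removed, the frequencies concentrate near the sphere of codimension two
\[
\Sigma_\tau=\{\xi\in\R^n:\ \xi_1=0,\ |\xi|=\tau\},
\]
and for rough coefficients this brings in restriction theory. Following the work of Haberman and Tataru \cite{HT} and of Caro and Rogers \cite{CR} on Lipschitz conductivities, Haberman \cite{Ha1} used the Tomas-Stein theorem to reach $W^{1,n}$ for $n=3,4$. Ham, Kwon and Lee \cite{HKL} and Ponce-Vanegas \cite{PV} used Tao's bilinear estimate \cite{Ta} for $n=5,6$. Bejenaru \cite{Be}, in his paper on the $(n-1)$-linear restriction estimate, lists this among the applications of the bilinear theory, and this application is our starting point. Recently Chen, Jiang, Liu and Tao \cite{CJLT} proved uniqueness for uniformly elliptic conductivities in $W^{1,2}$, and the companion paper \cite{SN} shows that this exponent is sharp.

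The magnetic case has an additional difficulty. Near $\Sigma_\tau$ the term $A\cdot\nabla$ is as strong as the Laplacian, so it does not become small as $\tau\to\infty$, even for smooth $A$. Uniqueness was proved by Sun \cite{Su} for small fields, by Nakamura, Sun and Uhlmann \cite{NSU} for smooth $A$, by Tolmasky \cite{To} for $A\in C^1$, and by Salo \cite{Sa} for Dini continuous $A$. The best results we know of are the following two. Krupchyk and Uhlmann \cite{KU} treat complex $A,q\in L^\infty$. Haberman \cite{Ha2} treats $n=3$, with $A$ small in $W^{s,3}$ for some $s>0$ and $q\in W^{-1,3}$.

To see the obstacle, let $\calE f(x)=\int_{\Sigma_\tau}e^{ix\cdot\xi}f(\xi)d\sigma(\xi)$. To control the magnetic term in operator norm one needs the bilinear estimate
\begin{equation}\label{bil}
\Big|\int a\,\calE f\,\overline{\calE g}\,dx\Big|\les\|a\|_{L^r}\|f\|_{L^2}\|g\|_{L^2}
\end{equation}
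for $a$ supported in the unit ball, uniformly in $\tau$. The Knapp example, with $f=g$ supported on a cap of diameter $\approx\tau^{1/2}$, shows that \eqref{bil} fails for every $r<\infty$. Averaging over the direction $e_1$ repairs only part of this loss in the works above. Our main theorem removes the obstacle completely.

\begin{theo}\label{mainT}
Let $n\geq3$, and let $(A_1,q_1)$ and $(A_2,q_2)$ be admissible pairs with $\calC_{A_1,q_1}=\calC_{A_2,q_2}$.

i) There is a real, compactly supported $\varphi\in H^1(\R^n)$ with $A_1-A_2=\nabla\varphi$. In particular $dA_1=dA_2$.

ii) If, in addition, $V_1,V_2\in L^{1+\epsilon_0}$ and $W_1,W_2\in L^{\frac n2+\epsilon_0}$ for some $\epsilon_0>0$, then $q_1=q_2$.
\end{theo}

The exponents for $A$ and $V$ in \eqref{adm} cannot be relaxed, even to weak type.

\begin{prop}\label{sharp}
Let $\Omega$ be a ball. There are pairs $(A_j,q_j)$, $j=1,2$, compactly supported in $\Omega$, which have the same Cauchy data and satisfy $dA_1\neq dA_2$ and $q_1\neq q_2$. One can take either $A_j\in L^{2,\infty}$ with $q_j$ smooth, or $A_j$ smooth with $0\leq q_j\in L^{1,\infty}$.
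\end{prop}

We record three features of Theorem \ref{mainT}:

- the threshold for $A$ is $L^2$ in every dimension, well below the scale-invariant space $L^n$;

- there is no smallness condition and no condition on $\partial\Omega$ or on the Dirichlet spectrum, and unique continuation for $L_{A,q}$ is not used;

- the curvature of $\Sigma_\tau$ plays no role. What matters is its codimension, which is the origin of the exponent $2$.

The proof has three ingredients. First, we count. Over the unit ball the sphere $\Sigma_\tau$ carries about $\tau^{n-2}$ independent waves, and a Knapp example occupies only a bounded number of them. We therefore allow ourselves to discard any subspace of dimension $o(\tau^{n-2})$. Cwikel's theorem then gives a substitute for \eqref{bil} with $r=2$, and no averaging is needed. Second, modulo such subspaces, the conjugated operator converges to a family of Cauchy-Riemann operators on the $2$-planes parallel to $e_1$. Third, the Born series of each planar operator converges however large $A$ is, and this convergence can be carried back to $\R^n$. Frequencies much larger than $\tau$ are handled by the diamagnetic inequality.

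Several ideas come from earlier work. Schatten class versions of restriction estimates were developed by Frank and Sabin \cite{FS}. The use of trace norms in place of operator norms in Calder\'on's problem is due to \cite{CJLT}. The weighted spaces are variants of those in \cite{HT}. The planar equation and its integrating factor are standard in the magnetic problem, see \cite{Su,NSU,ER}. Our notion of convergence is convergence in measure for operators \cite{FK}, combined with the moment method for Szeg\H o limit theorems \cite{GS}. The examples follow the idea of an infinite wall from \cite{GLU}.

One may ask whether part ii) holds with $\epsilon_0=0$. We do not prove this. The planar integrating factor is the exponential of an $H^1$ function, so it need not be bounded, and our argument needs a little room to pair it with $q$.

In the rest of this section we fix notation and state three standard results. Section \ref{sop} sets up the counting calculus. Section \ref{swave} relates waves near $\Sigma_\tau$ to planes, and Section \ref{scx} treats the planar operators. Section \ref{sma} proves Proposition \ref{indp} and deduces Theorem \ref{mainT} from it. The examples are given at the end.

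\subsection{Notation}

We write $B_r$ for the ball of radius $r$ centered at the origin. After a dilation we assume $\bar\Omega\subset B_1$. We use $D=-i\nabla$ and $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$. The $L^r$ norm is $\|\cdot\|_r$, the $L^2$ inner product is $\la\cdot,\cdot\ra$, and the Hilbert-Schmidt norm is $\|\cdot\|_{HS}$. Implicit constants may depend on the potentials and on fixed exponents and cutoffs, but never on $\tau$.

The singular values $s_1(T)\geq s_2(T)\geq\dots$ of compact operators obey the inequalities of Ky Fan and Horn (see \cite[Chapter 1]{Si2}):
\begin{equation}\label{horn}
s_{2j-1}(ST)\leq s_j(S)s_j(T),\qquad \prod_{i\leq j}s_i(ST)\leq\prod_{i\leq j}s_i(S)s_i(T).
\end{equation}

\subsection{Three results from spectral and elliptic theory}

\begin{theo}[Cwikel \cite{Cw}]\label{cwikel}
Let $2<r<\infty$, $w\in L^r(\R^d)$ and $m\in L^{r,\infty}(\R^d)$. Then $w\,m(D)$ is compact on $L^2(\R^d)$, and $s_j(w\,m(D))\leq C_{r,d}\|w\|_r\|m\|_{L^{r,\infty}}\,j^{-1/r}$.
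\end{theo}

\begin{theo}[Simon \cite{Si1}; see also {\cite[Theorems 7.21, 7.22]{LL}}]\label{simon}
Let $A\in L^2_{loc}$ be real and $0\leq V\in L^1_{loc}$. Then $C_c^\infty(\R^n)$ is dense in $\calH_{A,V}$ for the norm $(\|\nabla_Au\|_2^2+\|V^{1/2}u\|_2^2+\|u\|_2^2)^{1/2}$, and $|\nabla|u||\leq|\nabla_Au|$ on this space. The self-adjoint operator $H_A$ of the form $\|\nabla_Au\|_2^2$ satisfies $|e^{-tH_A}f|\leq e^{t\Delta}|f|$ for $t>0$.
\end{theo}

Consequently a solution in an open set may be tested against any element of $\calH_{A,q}$ with compact support in that set. Also, by the Sobolev inequality, for every $\epsilon>0$ we have
\begin{equation}\label{formb}
\int|W||u|^2dx\leq\epsilon\|\nabla_Au\|_2^2+C_\epsilon\|u\|_2^2.
\end{equation}

\begin{lema}\label{moser}
Let $(A,q)$ be admissible with $W\in L^{\frac n2+\epsilon_0}$. If $L_{A,q}u=0$ in $x+B_{2r}$ and $r\leq1$, then $\|u\|_{L^\infty(x+B_r)}^2\les r^{-n}\|u\|^2_{L^2(x+B_{2r})}$.
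\end{lema}

\begin{proof}
Let $u_\epsilon=(|u|^2+\epsilon^2)^{1/2}$, so that $u_\epsilon\nabla u_\epsilon=\re(\bar u\nabla_Au)$. Test the equation against $\varphi u/u_\epsilon$, with $0\leq\varphi\in C_c^\infty(x+B_{2r})$, and take the real part:
\[
\int\nabla u_\epsilon\cdot\nabla\varphi+\frac{\varphi}{u_\epsilon}\left(|\nabla_Au|^2-|\nabla u_\epsilon|^2+\re q\,|u|^2\right)dx=0.
\]
Since $|\nabla u_\epsilon|\leq|\nabla_Au|$ and $V\geq0$, letting $\epsilon\to0$ gives $-\Delta|u|\leq|W||u|$ weakly. The claim is now Moser's local bound for subsolutions \cite[Theorem 4.1]{HL}, rescaled to radius $r$.
\end{proof}

\section{Tools from operator theory}\label{sop}

Let $T$ be a bounded operator between Hilbert spaces and let $\kappa>0$. We denote by $\calN(\kappa,T)$ the least codimension of a subspace on which $\|Tf\|\leq\kappa\|f\|$. This is the dimension of the spectral subspace of $|T|$ for $(\kappa,\infty)$. For compact $T$ it is the number of singular values above $\kappa$. We have $\calN(\kappa,T^*)=\calN(\kappa,T)$, and intersecting subspaces gives
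\begin{equation}\label{fan}
\calN(\kappa+\kappa',S+T)\leq\calN(\kappa,S)+\calN(\kappa',T),\qquad
\calN(\kappa\kappa',ST)\leq\calN(\kappa,S)+\calN(\kappa',T).
\end{equation}
Moreover $\calN(\kappa,T)\leq\min(\rank T,\kappa^{-2}\|T\|_{HS}^2)$.

We work with two kinds of families. A $\tau$-family consists of bounded operators $T_\tau$, defined for all large $\tau$, between Hilbert spaces that may depend on $\tau$. A $P$-family is a measurable family of bounded operators $T_P$ on $L^2(\R^2)$, indexed by a measure space $(\calP,dP)$ of planes that is specified in the next section. No uniform bound on the norms is required. In the two cases we set, respectively,
\[
\nu(\kappa,T)=\limsup_{\tau\to\infty}\tau^{2-n}\calN(\kappa,T_\tau),\qquad
\nu(\kappa,T)=\int_{\calP}\calN(\kappa,T_P)\,dP.
\]
In both cases $\nu$ is invariant under adjoints and satisfies \eqref{fan}. We say that

- $T$ is \emph{tight} if $\nu(\kappa,T)\to0$ as $\kappa\to\infty$;

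- $T$ is \emph{negligible} if $\nu(\kappa,T)=0$ for all $\kappa>0$;

- $T^j\to T$ \emph{in measure} if $\nu(\kappa,T^j-T)\to0$ as $j\to\infty$, for all $\kappa>0$.

A uniformly bounded family is tight. A $\tau$-family is negligible if its norm tends to zero, or if its rank or its squared Hilbert-Schmidt norm is $o(\tau^{n-2})$. A $P$-family is negligible exactly when $T_P=0$ for almost every $P$.

\begin{lema}\label{alg}
i) Tight families are closed under sums, products, adjoints and limits in measure. So are negligible families. The product of a tight family and a negligible family, in either order, is negligible.

ii) If $S^j\to S$ and $T^j\to T$ in measure, with $S$ and $T$ tight, then $S^jT^j\to ST$ in measure.
\end{lema}

\begin{proof}
Part i) follows from \eqref{fan}. For its last claim use $\nu(\kappa,ST)\leq\nu(\kappa/M,S)+\nu(M,T)$, or the same inequality with the roles exchanged, and let $M\to\infty$. For ii), apply this inequality to the three terms in
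\[
S^jT^j-ST=(S^j-S)T+S(T^j-T)+(S^j-S)(T^j-T).\qedhere
\]
\end{proof}

The next lemma replaces the contraction argument.

\begin{lema}\label{born}
Let $K$ be a tight family such that $K^m\to0$ in measure as $m\to\infty$.

i) If $(I+K)R-I$ is negligible, then $R$ is tight and $R_m:=\sum_{i<m}(-K)^i\to R$ in measure.

ii) If $K$ is a $\tau$-family of compact operators, then the kernel and the cokernel of $I+K_\tau$ have dimension $o(\tau^{n-2})$.
\end{lema}

\begin{proof}
i) Since $R_m(I+K)=I-(-K)^m$ and $R_m$ is tight, we have
\begin{equation}\label{param}
R=R_m+E_m+(-K)^mR,\qquad E_m=R_m((I+K)R-I)\ \text{ negligible}.
\end{equation}
If $\|(R_m+E_m)f\|\leq\kappa\|f\|$ and $\|K^mRf\|\leq\frac12\|Rf\|$, then $\|Rf\|\leq2\kappa\|f\|$. Hence
\[
\nu(2\kappa,R)\leq\nu(\kappa,R_m+E_m)+\nu(\tfrac12,K^m).
\]
Letting $\kappa\to\infty$ and then $m\to\infty$ shows that $R$ is tight. Now $K^mR\to0$ in measure, and \eqref{param} gives $R_m\to R$.

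ii) On the kernel we have $K_\tau^m=\pm I$, so its dimension is at most $\calN(\frac12,K_\tau^m)$ for every $m$. The operator $I+K_\tau$ is Fredholm of index zero.
\end{proof}

\section{Waves near the sphere}\label{swave}

Fix an orthonormal basis with first vector $e_1$, and let $\S$ be the unit sphere of $e_1^\perp$. In frequency space we use the coordinates
\[
\xi=\eta_1e_1+(\tau+\eta_2)\theta,\qquad \theta\in\S,\quad\eta_2>-\tau,\qquad d\xi=(\tau+\eta_2)^{n-2}d\eta\,d\theta.
\]
Thus $|\eta|$ is the distance from $\xi$ to $\Sigma_\tau$. Let $\ell$ be the characteristic function of $\{|\xi|\leq20\tau\}$. For $0\leq\beta<1$ and $\lambda>0$,
\begin{equation}\label{vol}
\int_{|\eta|\leq\lambda}\ell\,|\eta|^{-2\beta}d\xi\les\tau^{n-2}\lambda^{2-2\beta}.
\end{equation}

The space $\calP$ consists of the parametrized planes
\[
P=P(\theta,y)=\{y+z_1e_1+z_2\theta:\ (z_1,z_2)\in\R^2\},\qquad\theta\in\S,\quad y\perp e_1,\theta,
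\]
with the measure $dP=(2\pi)^{2-n}dy\,d\theta$. The restriction of a function $w$ to $P$ is denoted by $w_P$ and is viewed as a function on $\R^2$. By Fubini's theorem,
\begin{equation}\label{fub}
\int_\calP\|w_P\|_r^r\,dP=c_n\|w\|_r^r.
\end{equation}

Let $w\in C_c^\infty(\R^n)$ and $m\in C_c(\R^2\times\S)$. For large $\tau$, the function $m_\tau(\xi)=m(\eta,\theta)$ is continuous and compactly supported. To these data we associate the pair
\[
\big(w\,m_\tau(D),\ w_P\,m(D,\theta)\big),
\]
formed by a $\tau$-family on $L^2(\R^n)$ and a $P$-family. We call \emph{elementary} any pair obtained from such pairs by finitely many sums, products and adjoints. Both members of an elementary pair are uniformly bounded.

Given a $\tau$-family $T$ on $L^2(\R^n)$ and a $P$-family $T_P$, we write $T\lto T_P$ if for every $\epsilon>0$ there is an elementary pair $(S,S_P)$ with
\[
\nu(\epsilon,T-S)\leq\epsilon,\qquad\nu(\epsilon,T_P-S_P)\leq\epsilon.
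\]
By Lemma \ref{alg} both families are then tight. The relation is preserved by sums, products and adjoints, by the addition of negligible families, and by passing to limits in measure on both sides.

\begin{lema}\label{szego}
If $T\lto T_P$, then $\nu(2\kappa,T)\leq\nu(\kappa,T_P)$ and $\nu(2\kappa,T_P)\leq\nu(\kappa,T)$ for all $\kappa>0$. In particular, if $T$ is negligible then $T_P=0$ for almost every $P$.
\end{lema}

\begin{proof}
We first compare traces. Consider a product of at least two generators or their adjoints. The generators are Hilbert-Schmidt, so the product is trace class. After a cyclic permutation and after merging neighboring factors of the same type, its trace is that of $w_1m_{1,\tau}(D)\cdots w_rm_{r,\tau}(D)$, for some $r\geq1$, $w_i\in C_c^\infty$ and $m_i\in C_c$. With $k_0=k_r=0$, this trace equals
\[
(2\pi)^{-nr}\int\prod_{i=1}^r\hat w_i(k_{i-1}-k_i)\,m_{i,\tau}(\xi+k_i)\,dk_1\cdots dk_{r-1}\,d\xi.
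\]
Put $\pi_\theta k=(k\cdot e_1,k\cdot\theta)$. For fixed $\eta,\theta,k$ we have $m_{i,\tau}(\xi+k)\to m_i(\eta+\pi_\theta k,\theta)$ as $\tau\to\infty$. The factor $m_{r,\tau}(\xi)$ confines $\eta$ to a compact set, and the $\hat w_i$ are Schwartz functions. By dominated convergence, $\tau^{2-n}$ times the trace tends to
\begin{equation}\label{limtr}
(2\pi)^{-nr}\int\prod_{i=1}^r\hat w_i(k_{i-1}-k_i)\,m_i(\eta+\pi_\theta k_i,\theta)\,dk_1\cdots dk_{r-1}\,d\eta\,d\theta.
\end{equation}
The planar trace is given by the same formula in dimension two, with $\widehat{(w_i)_P}$ in place of $\hat w_i$. Substitute
\[
\widehat{w_P}(\eta)=(2\pi)^{2-n}\int_{k'\perp e_1,\theta}\hat w(\eta_1e_1+\eta_2\theta+k')\,e^{ik'\cdot y}dk'
\]
and integrate in $y$ by the convolution theorem. This shows that the integral of the planar trace with respect to $dP$ is also \eqref{limtr}.

Hence $\tau^{2-n}\tr(S^*S)^j\to\int\tr(S_P^*S_P)^jdP$ for every elementary pair and every $j\geq1$. All the spectra lie in a fixed interval. Let $f$ be continuous and vanish near $0$. Approximating $f(x)/x$ uniformly by polynomials gives
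\[
\tau^{2-n}\tr f(S^*S)\to\int\tr f(S_P^*S_P)\,dP.
\]
Therefore $\nu(\kappa',S)\leq\nu(\kappa,S_P)$ and $\nu(\kappa',S_P)\leq\nu(\kappa,S)$ whenever $\kappa'>\kappa$. For general $T$, take $(S,S_P)$ as in the definition with $\epsilon<\kappa/2$. Then
\[
\nu(2\kappa,T)\leq\nu(2\kappa-\epsilon,S)+\epsilon\leq\nu(\kappa+\epsilon,S_P)+\epsilon\leq\nu(\kappa,T_P)+2\epsilon.
\]
Let $\epsilon\to0$. The other inequality is proved in the same way.
\end{proof}

Let $0<\beta<1$. A \emph{symbol of order $\beta$} is a family $m_\tau(\xi)$ with $|m_\tau|\les\ell\,|\eta|^{-\beta}$. We say that it has limit $m$ if $m$ is continuous on $(\R^2\setminus0)\times\S$ and, in the coordinates $(\eta,\theta)$, $m_\tau\to m$ uniformly on compact subsets of that set.

\begin{lema}\label{kL}
Let $m_\tau$ be a symbol of order $\beta$.

i) If $w\in L^{2/\beta}(\R^n)$, then $\nu(\kappa,w\,m_\tau(D))\les(\|w\|_{2/\beta}/\kappa)^{2/\beta}$.

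ii) If moreover $m_\tau$ has limit $m$, then $w\,m_\tau(D)\lto w_P\,m(D,\theta)$.

iii) If $w\in L^2(\R^n)$, then $\tau^{\beta-1}w\,m_\tau(D)$ is Hilbert-Schmidt for each $\tau$, and this family is negligible.
\end{lema}

\begin{proof}
i) By \eqref{vol}, $|\{|m_\tau|>\lambda\}|\les\tau^{n-2}\lambda^{-2/\beta}$. Apply Theorem \ref{cwikel} with $r=2/\beta$.

ii) We have $|m|\les|\eta|^{-\beta}$. By Theorem \ref{cwikel} on $\R^2$ and \eqref{fub}, the bound in i) also holds for $w_Pm(D,\theta)$. So we may assume $w\in C_c^\infty$. Choose $\rho\in C_c(\R^2\setminus0)$ with $0\leq\rho\leq1$ and $\rho=1$ for $M^{-1}\leq|\eta|\leq M$. The difference $\rho m_\tau-(\rho m)_\tau$ tends to zero uniformly, so it contributes a negligible family. The part of $(1-\rho)m_\tau$ where $|\eta|>M$ gives an operator of norm $O(M^{-\beta})$. By \eqref{vol}, the part where $|\eta|<M^{-1}$ gives an operator with squared Hilbert-Schmidt norm $O(\tau^{n-2}M^{2\beta-2})$. On the planes the corresponding bounds are $O(M^{-\beta})$ for the norm and $O(M^{2\beta-2})$ for the integral of the squared Hilbert-Schmidt norm. Let $M\to\infty$.

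iii) Since $|\eta|\les\tau$ on the support of $\ell$, \eqref{vol} gives $\|\tau^{\beta-1}w\,m_\tau(D)\|_{HS}^2\les\tau^{n-2}\|w\|_2^2$. So again we may assume $w\in C_c^\infty$. Then $w\,m_\tau(D)$ is tight by i), and $\tau^{\beta-1}\to0$.
\end{proof}

Writing $a\in L^2$ as the product of a function in $L^{2/\beta}$ and a function in $L^{2/(1-\beta)}$, and using part i) twice, we obtain the substitute for \eqref{bil} announced in the introduction.

\section{Tools and results from complex analysis}\label{scx}

From now on we fix $0<b<1$. We identify $\R^2$ with $\C$ by $z=z_1+iz_2$ and set
\[
Z_+=D_2-iD_1=-2\bar\partial,\qquad Z_-=D_2+iD_1=2\partial.
\]
Their inverses are the convolutions with $-\frac1{2\pi z}$ and $\frac1{2\pi\bar z}$. Let $Z$ be either operator, and put $r_0=\frac2{2-b}$ and $r_1=\frac2{1-b}$. By the Hardy-Littlewood-Sobolev and Calder\'on-Zygmund inequalities, the maps
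\[
|D|^bZ^{-1}:L^{r_0}\to L^2,\qquad|D|^{-b}:L^2\to L^{r_1}
\]
are bounded. Multiplication by an $L^2$ function maps $L^{r_1}$ to $L^{r_0}$.

\begin{lema}\label{plane}
Let $\alpha\in L^2(\R^2)$ have compact support. Put $\phi=Z^{-1}\alpha$ and $K=|D|^bZ^{-1}\alpha|D|^{-b}$.

i) If $U\in L^{r_1}$ solves $ZU+\alpha U=F\in L^{r_0}$, then $Z(e^\phi U)=e^\phi F$. If $F=0$ then $U=0$.

ii) The operator $K$ is compact on $L^2$, $s_j(K)\les\|\alpha\|_2\,j^{-1/2}$, and $K$ has spectral radius zero.

iii) For $F\in L^{r_0}$, the function $GF:=|D|^{-b}(I+K)^{-1}|D|^bZ^{-1}F$ is the unique solution in $L^{r_1}$ of $ZU+\alpha U=F$.
\end{lema}

\begin{proof}
i) The function $\phi$ belongs to $H^1_{loc}$. Outside the support of $\alpha$ it is holomorphic or antiholomorphic, and it tends to zero at infinity. By Trudinger's inequality, $e^\phi\in L^r_{loc}$ for all $r<\infty$, so $e^\phi\in W^{1,r}_{loc}$ for all $r<2$. Since $ZU\in L^{r_0}$, we have $U\in W^{1,r_0}_{loc}$. As $r_0>1$ and $r_1>2$, the product rule applies and gives $Z(e^\phi U)=e^\phi F$. If $F=0$, then $e^\phi U$ or its conjugate is entire and lies in $L^{r_1}$, so it vanishes.

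ii) Write $\alpha=\alpha'\alpha''$ with $|\alpha'|=|\alpha|^{1-b}$ and $|\alpha''|=|\alpha|^b$. Apply Theorem \ref{cwikel} to the adjoint of $|D|^bZ^{-1}\alpha'$ and to $\alpha''|D|^{-b}$, and then use \eqref{horn}. This gives the bound on $s_j(K)$. If $K\psi=\mu\psi$ with $\mu\neq0$, then $U=|D|^{-b}\psi\in L^{r_1}$ solves $ZU-\mu^{-1}\alpha U=0$. By i), applied to $-\mu^{-1}\alpha$, we get $\psi=0$.

iii) The function $U=GF$ satisfies $U=Z^{-1}(F-\alpha U)$. Uniqueness was proved in i).
\end{proof}

Now let $A\in L^2(\R^n;\R^n)$ have compact support. For almost every $P=P(\theta,y)$, Lemma \ref{plane} applies to $Z_\pm$ and
\[
\alpha^\pm=A_P\cdot(\theta\mp ie_1).
\]
We denote the resulting objects by $\phi^\pm$, $K_P^\pm$ and $G_P^\pm$, and we omit the sign when it is fixed. Since $A$ is real, the formulas for $Z_\pm^{-1}$ give
\begin{equation}\label{conj}
\phi^-=-\overline{\phi^+}.
\end{equation}

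\begin{lema}\label{nil}
The $P$-family $K_P$ is tight, and $K_P^m\to0$ in measure. Consequently $\sum_{i<m}(-K_P)^i\to(I+K_P)^{-1}$ in measure.
\end{lema}

\begin{proof}
By Horn's inequality and Lemma \ref{plane} ii),
\[
s_j(K_P^m)\leq\Big(\prod_{i\leq j}s_i(K_P)\Big)^{m/j}\leq\big(C\|A_P\|_2\,j^{-1/2}\big)^m,
\]
with $C$ independent of $m$ and $P$. Thus $\calN(\kappa,K_P^m)\leq C^2\kappa^{-2/m}\|A_P\|_2^2$, and the right side is integrable in $P$ by \eqref{fub}. The case $m=1$ gives tightness. For almost every $P$ we have $\|K_P^m\|\to0$, so $\calN(\kappa,K_P^m)=0$ for large $m$. Dominated convergence gives $\nu(\kappa,K_P^m)\to0$. The last claim is Lemma \ref{born} i).
\end{proof}

\section{Main Argument}\label{sma}

Fix an admissible pair $(A,q)$ and a sign $\pm$. Write $\calH=\calH_{A,q}$ and $L_\tau=e^{\mp\tau x_1}L_{A,q}e^{\pm\tau x_1}$. The form of $L_\tau$ is
\[
\calB(U,\Phi)=\int(\nabla_A\pm\tau e_1)U\cdot\overline{(\nabla_A\mp\tau e_1)\Phi}+qU\bar\Phi\,dx.
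\]
For $h\in\calH$ put $\|h\|_\tau^2=\|\nabla_Ah\|_2^2+\|V^{1/2}h\|_2^2+\tau^2\|h\|_2^2$. For $\beta\in\{b,1-b\}$, let $X^\beta$ be the Hilbert space of sums $U=U_l+U_h$ such that
\[
\widehat{U_l}=\ell\,\widehat{U_l},\qquad|\eta|^\beta\widehat{U_l}\in L^2,\qquad U_h\in\calH,\qquad\ell\,\widehat{U_h}=0,
\]
where $\widehat{U_l}$ is a function. The norm is
\[
\|U\|_{X^\beta}^2=\||\eta|^\beta U_l\|_2^2+\tau^{2\beta-2}\|U_h\|_\tau^2.
\]
Here and below, functions of $\xi$ applied to functions of $x$ act as Fourier multipliers. By \eqref{vol} and the Cauchy-Schwarz inequality,
\begin{equation}\label{basic}
\|U_l\|_\infty+\tau^{-1}\|\nabla U_l\|_\infty\les\tau^{\frac n2-\beta}\|U\|_{X^\beta},\qquad\|U_h\|_2\leq\tau^{-\beta}\|U\|_{X^\beta}.
\end{equation}
So the elements of $X^\beta$ are locally in $\calH$. If $f\in\calH$, then $\ell(D)f$ lies in $H^1\cap L^\infty\subset\calH$. It follows that, for fixed $\tau$, $\calH$ embeds continuously and densely in $X^\beta$. By Theorem \ref{simon}, $C_c^\infty$ is dense in $X^\beta$ as well.

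Fix $\chi\in C_c^\infty(\R^n\setminus\bar B_2)$, real and equal to $1$ for $3\leq|x|\leq6$. Theorem \ref{mainT} will be deduced from the following

\begin{prop}\label{indp}
For all large $\tau$ there are an orthogonal projection $\Pi$ on $L^2(\R^n)$, with $\rank(I-\Pi)=o(\tau^{n-2})$, and a bounded operator $\calG:L^2(\R^n)\to X^b$, such that the following hold.

i) $L_\tau\calG F=2\tau\chi\Pi F$ in $\R^n$, for every $F\in L^2$.

ii) The space $\{U\in X^b:L_\tau U=0\}$ has dimension $o(\tau^{n-2})$.

iii) For every $w\in C_c^\infty(\R^n)$,
\begin{equation}\label{limG}
w\,\calG\lto w_P\,G_P\,\chi_P.
\end{equation}
If $W\in L^{\frac n2+\epsilon_0}$, then \eqref{limG} also holds for every $w\in L^{2/b}$ supported in $B_1$.
\end{prop}

The proof occupies the next three subsections.

\subsection{The high frequencies}

When $A$ is only in $L^2$, a function with high frequencies can have small magnetic energy. We show that there are few such functions.

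\begin{lema}\label{high}
There is a negligible, uniformly bounded $\tau$-family $\Theta$ of compact self-adjoint operators on $L^2(\R^n)$ with the following property. For large $\tau$ and all $h\in\calH$ with $\ell\hat h=0$,
\begin{equation}\label{coer}
\re\calB(h,h)+24\tau^2\la\Theta h,h\ra\geq\tfrac12\|h\|_\tau^2.
\end{equation}
\end{lema}

\begin{proof}
Let $A'=A1_{|A|>\sqrt\tau}$, so that $\|A'\|_2\to0$. Let $t=(20\tau)^{-2}$. Choose $\chi_0\in C_c^\infty$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $B_2$, and set
\[
\Theta=\chi_0\big(e^{-tH_{A'}}-e^{t\Delta}\big)\chi_0.
\]
By Theorem \ref{simon}, the kernels $k'$ and $k_0$ of the two semigroups satisfy $|k'|\leq k_0\les t^{-n/2}$. Hence $|k'-k_0|^2\leq2k_0\re(k_0-k')$, and
\[
\|\Theta\|_{HS}^2\les t^{-n/2}\big\la(e^{t\Delta}-e^{-tH_{A'}})\chi_0,\chi_0\big\ra.
\]
We have $1-x\leq e^{-x}\leq1-x+x^2$ for $x\geq0$. Since $\chi_0$ is real, $\|\nabla_{A'}\chi_0\|_2^2=\|\nabla\chi_0\|_2^2+\|A'\|_2^2$. The spectral theorem now gives
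\[
\|\Theta\|_{HS}^2\les t^{-n/2}\big(t\|A'\|_2^2+t^2\|\Delta\chi_0\|_2^2\big)=o(\tau^{n-2}).
\]
So $\Theta$ is negligible.

Let $v=\chi_0h$. Since $t|\xi|^2\geq1$ where $\ell=0$,
\[
\tfrac12\|(1-\ell)v\|_2^2\leq\la(1-e^{t\Delta})v,v\ra=\la(1-e^{-tH_{A'}})v,v\ra+\la\Theta h,h\ra\leq t\|\nabla_{A'}v\|_2^2+\la\Theta h,h\ra,
\]
and $\|(1-\ell)(h-v)\|_2^2\leq t\|\nabla(h-v)\|_2^2$. Now $|A-A'|\leq\sqrt\tau$, and $A=0$ on the support of $h-v$. So both $\|\nabla_{A'}v\|_2^2$ and $\|\nabla(h-v)\|_2^2$ are at most $2\|\nabla_Ah\|_2^2+C\tau\|h\|_2^2$. As $h=(1-\ell)h$, we obtain
\[
\|h\|_2^2\leq12t\|\nabla_Ah\|_2^2+4\la\Theta h,h\ra+C\tau^{-1}\|h\|_2^2.
\]
For large $\tau$ this implies $3\tau^2\|h\|_2^2\leq\frac14\|\nabla_Ah\|_2^2+24\tau^2\la\Theta h,h\ra$. On the other hand, by \eqref{formb},
\[
\re\calB(h,h)=\|\nabla_Ah\|_2^2-\tau^2\|h\|_2^2+\re\int q|h|^2\geq\tfrac34\|\nabla_Ah\|_2^2+\|V^{1/2}h\|_2^2-2\tau^2\|h\|_2^2.
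\]
These two inequalities give \eqref{coer}.
\end{proof}

\subsection{Reduction to the planar operator}\label{red}

Let $\zeta(\xi)=\xi\mp i\tau e_1$. The symbol of $L_\tau$ for $A=q=0$ is
\[
p=\zeta\cdot\zeta=\eta_1^2+\eta_2(2\tau+\eta_2)\mp2i\tau\eta_1.
\]
On the support of $\ell$ we have $|\zeta|\les\tau$ and $|p|\approx\tau|\eta|$. For the lower bound, note that $|p|\geq2\tau|\eta_1|$ and $|p|\geq\tau|\eta_2|-20\tau|\eta_1|$. Locally uniformly in $\eta$,
\begin{equation}\label{symlim}
\frac p{2\tau}\to\eta_2\mp i\eta_1,\qquad\frac\zeta\tau\to\theta\mp ie_1.
\end{equation}
The first limit is the symbol of $Z_\pm$.

We compare $\calB$ with the form
\[
\calB_0(U,\Phi)=\la p(D)U_l,\Phi_l\ra+\calB(U_h,\Phi_h)+24\tau^2\la\Theta U_h,\Phi_h\ra.
\]
By \eqref{formb}, the high frequency part of $\calB_0$ is bounded by $C\|U_h\|_\tau\|\Phi_h\|_\tau$. The weights in the norms of $X^b$ and $X^{1-b}$ have product $|\eta|$ at low frequencies and $\tau^{-1}$ at high frequencies. Hence, by \eqref{coer} and the Lax-Milgram lemma, $(2\tau)^{-1}\calB_0$ defines an isomorphism $J$ from $X^b$ onto the antidual of $X^{1-b}$. Both $J$ and $J^{-1}$ are uniformly bounded.

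The form $(2\tau)^{-1}(\calB-\calB_0)$ has four blocks. We compute them for $U,\Phi\in\calH$ and extend them by continuity. A block is called negligible if the operator it defines is negligible.

\emph{The high-high block} is $-12\tau\la\Theta U_h,\Phi_h\ra$. By \eqref{basic} and Lemma \ref{high} it is compact and negligible.

\emph{The two mixed blocks.} Let $U\in X^\beta\cap L^2$ have only low frequencies, and let $h\in X^{1-\beta}$ have only high frequencies. The part of $\calB(U,h)$ that contains neither $A$ nor $q$ equals $\la p(D)U,h\ra=0$. The integration by parts is justified by approximating $h$ by test functions in $\calH$. Therefore
\[
\calB(U,h)=\int(\nabla\pm\tau e_1)U\cdot\overline{iAh}+iAU\cdot\overline{(\nabla_A\mp\tau e_1)h}+qU\bar h\,dx.
\]
Let $a=|A|+|q|^{1/2}\in L^2$. We have $\||q|^{1/2}h\|_2\les\|h\|_\tau=\tau^\beta\|h\|_{X^{1-\beta}}$, and so
\[
\tau^{-1}|\calB(U,h)|\les\tau^{\beta-1}\big(\|aU\|_2+\tau^{-1}\|a\nabla U\|_2\big)\|h\|_{X^{1-\beta}}.
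\]
The same bound holds for $\calB(h,U)$, which is the conjugate of the corresponding expression for $\bar q$ and the opposite sign. The symbols $\ell|\eta|^{-\beta}$ and $\tau^{-1}\xi_j\ell|\eta|^{-\beta}$ have order $\beta$. By Lemma \ref{kL} iii), with $\beta=b$ and with $\beta=1-b$, both mixed blocks are compact and negligible.

\emph{The low-low block} is the form of
\[
(2\tau)^{-1}\big(A\cdot\zeta(D)+\zeta(D)\cdot A\big)+(2\tau)^{-1}(|A|^2+q).
\]
Write $|A|^2+q=a'a''$ with $a',a''\in L^2$, and $\tau^{-1}=\tau^{b-1}\tau^{-b}$. Then the second term is a product of two operators as in Lemma \ref{kL} iii), so it is compact and negligible. To describe the first term, identify the low frequency part of $X^b$ with $\ell(D)L^2$ by $U_l\mapsto|\eta|^bU_l$. After composition with $J^{-1}$, the first term becomes
\[
K=\ell\,|\eta|^bp^{-1}\big(A\cdot\zeta(D)+\zeta(D)\cdot A\big)\,\ell\,|\eta|^{-b},
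\]
which we regard as an operator on $L^2(\R^n)$. Factor each component of $A$ into a function in $L^{2/(1-b)}$ and a function in $L^{2/b}$. Then $K$ is a finite sum of products $T_1^*T_2$, where $T_1$ and $T_2$ are as in Lemma \ref{kL} ii), of orders $1-b$ and $b$. So $K$ is compact. By \eqref{symlim}, each of its two terms has limit $\frac12K_P$. Hence
\begin{equation}\label{limK}
K\lto K_P.
\end{equation}

In summary, $(2\tau)^{-1}\calB$ is the form of $J(I+\calK)$, where
\begin{equation}\label{split}
\calK=(K\oplus0)+\calK',\qquad\calK\text{ is compact},\qquad\calK'\text{ is negligible}.
\end{equation}
By \eqref{basic}, the extended form $\calB(U,\Phi)$ is still given by its integral formula when $U\in X^b$ and $\Phi\in C_c^\infty$. Test functions are dense in $X^{1-b}$. So for $U\in X^b$ and $F\in L^2$, the equation $L_\tau U=2\tau\chi F$ in the sense of distributions is equivalent to
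\begin{equation}\label{eqn}
(I+\calK)U=\calI F,\qquad\calI F:=J^{-1}(\chi F).
\end{equation}
The low frequency component of $\calI$ is $2\tau\ell|\eta|^bp^{-1}\chi$. By Lemma \ref{kL} ii) and \eqref{symlim},
\begin{equation}\label{limI}
2\tau\ell\,|\eta|^bp^{-1}\chi\lto|D|^bZ_\pm^{-1}\chi_P.
\end{equation}
By \eqref{basic}, the high frequency component of $\calI$ has norm $O(\tau^{b-1})$, so it is negligible. In particular $\calI$ is tight.

\subsection{Summing the Born series}

By \eqref{limK} we have $K^m\lto K_P^m$ for every $m\geq1$. Lemmas \ref{szego} and \ref{nil} give
\[
\nu(2\kappa,K^m)\leq\nu(\kappa,K_P^m)\to0\qquad\text{as }m\to\infty.
\]
By \eqref{split} and Lemma \ref{alg}, $\calK$ is tight and $\calK^m-(K^m\oplus0)$ is negligible. Thus $\calK^m\to0$ in measure. Lemma \ref{born} ii) and \eqref{eqn} now prove part ii) of Proposition \ref{indp}.

The range of $I+\calK$ is closed and has codimension $o(\tau^{n-2})$. Let $\calR$ be a bounded right inverse on this range, extended by zero on its orthogonal complement. Then $(I+\calK)\calR-I$ has rank $o(\tau^{n-2})$. By Lemma \ref{born} i), $\calR$ is tight and $\sum_{i<m}(-\calK)^i\to\calR$ in measure. Let $\Pi$ be the orthogonal projection onto the space of those $F$ for which $\calI F$ lies in the range of $I+\calK$, and define
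\[
\calG=\calR\,\calI\,\Pi.
\]
Then $\rank(I-\Pi)=o(\tau^{n-2})$, the family $\calG$ is tight, and part i) holds.

For part iii) we split $w\calG F=w(\calG F)_l+w(\calG F)_h$. Let $w\in L^{2/b}$. In our identification the map $U\mapsto wU_l$ is $w\,\ell|\eta|^{-b}$, which is tight. So the family $F\mapsto w(\calG F)_l$ is the limit in measure of families that differ by negligible ones from
\[
w\,\ell|\eta|^{-b}\sum_{i<m}(-K)^i\,2\tau\ell|\eta|^bp^{-1}\chi\ \lto\ w_P|D|^{-b}\sum_{i<m}(-K_P)^i\,|D|^bZ_\pm^{-1}\chi_P.
\]
Here we used Lemma \ref{kL} ii), \eqref{limK} and \eqref{limI}. By Lemma \ref{nil} the right side converges in measure to $w_PG_P\chi_P$. It remains to show that $F\mapsto w(\calG F)_h$ is negligible.

If $w$ is bounded, this follows from the second inequality in \eqref{basic} and the tightness of $\calG$. Suppose now that $W\in L^{\frac n2+\epsilon_0}$ and that $w\in L^{2/b}$ is supported in $B_1$. The range of $\calG$ lies in the closed subspace
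\[
\calS=\{U\in X^b:\ L_\tau U=0\text{ in }B_2\}.
\]
For $U\in\calS$, apply Lemma \ref{moser} with $r=\tau^{-1}$ to $e^{\pm\tau x_1}U$. The exponential is constant up to a bounded factor on balls of radius $2\tau^{-1}$. Together with \eqref{basic} this gives
\[
\|U\|_{L^\infty(B_1)}\les\|U_l\|_\infty+\tau^{\frac n2}\|U_h\|_2\les\tau^{\frac n2-b}\|U\|_{X^b}.
\]
The same bound then holds for $U_h=U-U_l$. Apply it to a countable dense set of unit vectors in the span of a finite orthonormal system $\{U^i\}\subset\calS$. We get $\sum_i|U^i_h(x)|^2\les\tau^{n-2b}$ for almost every $x\in B_1$.

Given $\epsilon>0$, let $w'=w1_{|w|>\epsilon\tau^b}$. The map $U\mapsto(w-w')U_h$ has norm at most $\epsilon$, by \eqref{basic}. The squared Hilbert-Schmidt norm of $U\mapsto w'U_h$ on $\calS$ is at most
\[
C\tau^{n-2b}\|w'\|_2^2\leq C\tau^{n-2b}(\epsilon\tau^b)^{2-\frac2b}\int_{|w|>\epsilon\tau^b}|w|^{\frac2b}dx=o(\tau^{n-2}).
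\]
Hence $U\mapsto wU_h$ is bounded on $\calS$ for each $\tau$, and it is negligible. Since $\calG$ is tight, the proof of Proposition \ref{indp} is complete.

\subsection{The magnetic field}\label{mag}

We turn to Theorem \ref{mainT}. A subscript $j$ marks the objects attached to $(A_j,q_j)$. The equality of the Cauchy data is used only through the following property.

\smallskip
(T) \emph{If $u_2$ is locally in $\calH_2$ and $L_2u_2=0$ in $B_2$, then there is $u_1$, locally in $\calH_1$, such that $L_1u_1=0$ in $B_2$ and $u_1=u_2$ outside $B_1$.}
\smallskip

To prove it, take $\chi_0\in C_c^\infty$ equal to $1$ on $B_2$. Let $v\in\calH_1$ be a solution in $\Omega$ with the same Cauchy data as $\chi_0u_2$. The gradients of $v$ and $\chi_0u_2$ agree almost everywhere outside $\Omega$, and their Neumann data agree. So $L_1v=L_2(\chi_0u_2)$ in $\R^n$, and $u_1=v+(1-\chi_0)u_2$ has the required properties. Note that any $u_1$ as in (T) satisfies $L_1u_1=L_2u_2$ in all of $\R^n$, because both operators equal $-\Delta$ outside $\bar B_1$.

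Fix the direction $e_1$, the sign $+$ and $b=\frac12$. Let $F$ lie in the range of both $\Pi_1$ and $\Pi_2$. Apply (T) to $u_2=e^{\tau x_1}\calG_2F$, and set $U=e^{-\tau x_1}u_1$. Then
\[
U=(\calG_2F)_l+\big[\chi_0U-\chi_0(\calG_2F)_l+(1-\chi_0)(\calG_2F)_h\big].
\]
The bracket belongs to $\calH_1$, so $U\in X_1^b$. Also $L_{1,\tau}U=2\tau\chi F$. Thus $U-\calG_1F$ belongs to the space in Proposition \ref{indp} ii). Since $\chi U=\chi\calG_2F$, we conclude that $\chi\calG_1-\chi\calG_2$ has rank $o(\tau^{n-2})$. By \eqref{limG} and Lemma \ref{szego},
\begin{equation}\label{Geq}
\chi_PG_{1,P}\chi_P=\chi_PG_{2,P}\chi_P\qquad\text{for almost every }P.
\end{equation}

Fix $g\in C_c^\infty(B_5)$ with $g=1$ on $B_4$. Let $P$ be a plane that meets $B_1$ and satisfies \eqref{Geq}. The function $F=e^{-\phi_1}Z_+g_P$ is smooth and supported where $4\leq|x|\leq5$, and $\chi=1$ there. By Lemma \ref{plane} iii), $G_{1,P}F=e^{-\phi_1}g_P$. By Lemma \ref{plane} i), $e^{\phi_2}G_{2,P}F$ is holomorphic in the disc $P\cap B_4$. By \eqref{Geq} it equals $e^{\phi_2-\phi_1}$ on the annulus $P\cap\{3<|x|<4\}$.

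The function $e^{\phi_2-\phi_1}$ is holomorphic on $P\setminus\bar B_1$ and tends to $1$ at infinity. Gluing the two functions gives an entire function, which is identically $1$ by Liouville's theorem. Hence $\phi_1=\phi_2$ near infinity. Comparing the coefficients of $1/z$ gives $\int(\alpha_1^+-\alpha_2^+)=0$. The imaginary part of this identity is
\[
\int_Pe_1\cdot(A_1-A_2)=0\qquad\text{for almost every }P.
\]
For planes that miss $B_1$ this is trivially true.

Now take the Fourier transform in $y$ and use the continuity of $\hat A_j$. We obtain $e_1\cdot(\hat A_1-\hat A_2)(k)=0$ whenever $k$ is orthogonal to $e_1$ and to some $\theta\in\S$. Since $n\geq3$, this covers every $k\perp e_1$. The unit vector $e_1$ was arbitrary, so $(\hat A_1-\hat A_2)(k)$ is parallel to $k$. This means that $d(A_1-A_2)=0$ in $\R^n$. Therefore $A_1-A_2=\nabla\varphi$ for a real $\varphi\in H^1_{loc}$. It is constant outside a ball $B_r\supset\bar\Omega$ with $r<1$, and we take this constant to be zero. This proves part i) of Theorem \ref{mainT}.

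\subsection{Conclusion}

It remains to prove part ii). We have $\nabla_{A_2}(e^{i\varphi}u)=e^{i\varphi}\nabla_{A_1}u$. So multiplication by $e^{i\varphi}$ maps $\calH_{A_1,q_1}$ onto $\calH_{A_2,q_1}$, preserves the form, and is the identity outside $B_1$. Hence (T) holds for the pairs $(A_2,q_1)$ and $(A_2,q_2)$. All potentials are supported in $B_1$, and from now on we assume $A_1=A_2=A$.

Let $u_2$ and $u'$ solve $L_{A,q_2}u_2=0$ and $L_{A,\bar q_1}u'=0$ in $B_2$. We claim that
\begin{equation}\label{ident}
\int(q_1-q_2)\,u_2\,\overline{u'}\,dx=0.
\end{equation}
Let $u_1$ be given by (T). By Lemma \ref{moser} the three solutions are locally bounded in $B_2$, so they belong locally to both energy spaces there. Let $\chi_1\in C_c^\infty(B_2)$ equal $1$ near $\bar B_1$. Then
\[
0=Q_{A,q_1}(u_1,\chi_1u')-Q_{A,q_2}(u_2,\chi_1u')=Q_{A,q_1}(u_1-u_2,u')+\int(q_1-q_2)u_2\overline{u'}\,dx.
\]
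The first term on the right is the conjugate of $Q_{A,\bar q_1}(u',u_1-u_2)$. It vanishes because $u_1-u_2$ is supported in $\bar B_1$. This proves \eqref{ident}.

Choose $b=1/(1+\epsilon_0)$ and write $q_1-q_2=w^+\overline{w^-}$, with $|w^\pm|=|q_1-q_2|^{1/2}\in L^{2/b}$. Let $\calG^+$ be the operator of Proposition \ref{indp} for $(A,q_2)$ and the sign $+$. Let $\calG^-$ be the one for $(A,\bar q_1)$ and the sign $-$. Apply \eqref{ident} to $u_2=e^{\tau x_1}\calG^+F^+$ and $u'=e^{-\tau x_1}\calG^-F^-$. The exponentials cancel, and we find $(w^-\calG^-)^*(w^+\calG^+)=0$. By \eqref{limG} and Lemma \ref{szego}, for almost every $P$,
\[
\int_{\R^2}(q_1-q_2)_P\;G_P^+(\chi_PF^+)\;\overline{G_P^-(\chi_PF^-)}=0\qquad\text{for all }F^\pm\in L^2(\R^2).
\]
Take $F^\pm=e^{-\phi^\pm}Z_\pm g_P$, with $g$ as in Section \ref{mag}. Then $G_P^\pm(\chi_PF^\pm)=e^{-\phi^\pm}g_P$. By \eqref{conj} the two integrating factors cancel, and so $\int_P(q_1-q_2)=0$ for almost every $P$. As before, this gives $\hat q_1(k)=\hat q_2(k)$ for all $k\perp e_1$. Since $e_1$ is arbitrary, $q_1=q_2$. Theorem \ref{mainT} is proved.

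\subsection{Argument for Proposition \ref{sharp}}

For these more singular pairs we add the requirement $Au\in L^1_{loc}$ to the definition of $\calH_{A,q}$. A solution is tested against the elements of $\calH_{A,q}$ with compact support in $\Omega$. The potentials vanish near $\partial\Omega$, so the Cauchy data have their usual meaning.

By scaling we may take $\Omega=B_2$. Let $a(r)=|r-1|^{-1/2}$ for $|r-1|<\frac12$, and $a(r)=0$ otherwise. We use one of the two pairs
\[
(A_1,q_1)=\big(a(|x|)(-x_2,x_1,0,\dots,0),\,0\big)\qquad\text{or}\qquad(A_1,q_1)=\big(0,\,a(|x|)^2\big).
\]
In the first, $A_1\in L^{2,\infty}$. In the second, $q_1\in L^{1,\infty}$. We obtain $(A_2,q_2)$ by adding a vector field that is not closed and a nonzero nonnegative function, both in $C_c^\infty(B_{1/4})$.

We claim that every $u\in\calH_{A_j,q_j}$ has zero trace on the unit sphere. Near this sphere $x\cdot A_j=0$, so $\partial_ru\in L^2$ there. Thus $r\mapsto u(r\,\cdot)$ is continuous near $r=1$, with values in $L^2$ of the unit sphere. For the second pair we have $au\in L^2$, while $a\notin L^2$ near $r=1$, and the claim follows.

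For the first pair, let $Y=x_1\partial_2-x_2\partial_1$. Then $Yu+ia(|x|)(x_1^2+x_2^2)u\in L^2$ near the sphere. Let $\psi$ be a smooth function on the unit sphere, and put
\[
m(r)=\int u(r\sigma)(\sigma_1^2+\sigma_2^2)\psi(\sigma)\,d\sigma.
\]
Integrate against $\psi$ on each sphere and move $Y$ onto $\psi$. This shows that $am\in L^2$ near $r=1$. As $m$ is continuous and $a\notin L^2$, we get $m(1)=0$. Since $\psi$ is arbitrary, the claim follows.

Consequently multiplication by $1_{|x|>1}$ maps each of the two energy spaces into both of them. Let $u$ be a solution for one pair, and let $\varphi$ be a test element for the other. The two pairs agree for $|x|>1$. So the form of the second pair at $(1_{|x|>1}u,\varphi)$ equals the form of the first pair at $(u,1_{|x|>1}\varphi)$, which is zero. Thus $1_{|x|>1}u$ is a solution for the other pair, with the same Cauchy data as $u$. This proves Proposition \ref{sharp}.

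\end{document}
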